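\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Nklt}{\operatorname{Nklt}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
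\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{On the Hacon--Han connectedness principle for excellent schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\Delta)$ be a log pair, projective over an excellent scheme $S$ with a dualizing complex, whose anti-log canonical divisor is relatively nef. We prove that the non-klt locus meets a connected fiber in at most two connected components, and that two components occur only for a $\Pp^1$-link. This holds in every dimension and in equal or mixed characteristic. The non-klt locus is the usual one, defined by divisors, and no hypothesis on resolution of singularities or on the minimal model program is made.
\end{abstract}

\maketitle

\section{Introduction}

We work over a Noetherian excellent scheme with a dualizing complex. Its residue fields are arbitrary.

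Let $\pi:X\to S$ be a projective morphism with connected fibers and $(X,\Delta)$ a log pair. For varieties in characteristic zero, Shokurov and Koll\'ar showed that $\Nklt(X,\Delta)\to S$ has connected fibers if $-(K_X+\Delta)$ is nef and big over $S$ \cite[Theorem 17.4]{Kol92}. The pair $(\Pp^1,\{0\}+\{\infty\})$ shows that bigness is needed. Hacon and Han \cite{HH19} proposed that nothing worse happens without it.

\begin{conjecture}\label{conj}
If $-(K_X+\Delta)$ is $\pi$-nef, then every fiber of $\Nklt(X,\Delta)\to S$ has at most two connected components.
\end{conjecture}

For varieties in characteristic zero, the case of surfaces is due to Prokhorov \cite{Pro01}, and the log Calabi--Yau case to Fujino \cite{Fuj00} and Koll\'ar--Kov\'acs \cite{KK10}. Hacon and Han proved the conjecture in dimension at most four, and in general assuming the termination of klt flips \cite[Theorem 1.2]{HH19}. Birkar \cite{Bir24} and Filipazzi--Svaldi \cite{FS23} removed this assumption, and Das \cite{Das26} recently treated compact K\"ahler varieties. These proofs rest on the minimal model program. In characteristic $p>5$, Filipazzi and Waldron \cite{FW24} proved a connectedness principle for threefolds. Kawakita \cite{Kaw15} studied the connectedness lemma over formal power series rings in characteristic zero.

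We prove the conjecture for all excellent schemes with a dualizing complex. As in \cite{Bir24,FS23}, morphisms are projective, whereas \cite{HH19} states the conjecture for proper morphisms.

\begin{theorem}\label{thm:main}
Let $(X,\Delta)$ be a log pair and $\pi:X\to S$ a projective morphism such that $-(K_X+\Delta)$ is $\pi$-nef. Suppose that $\pi^{-1}(s)$ is connected and $\pi^{-1}(s)\cap\Nklt(X,\Delta)$ is disconnected, for a point $s\in S$. Then
\begin{enumerate}
\item $\pi^{-1}(s)\cap\Nklt(X,\Delta)$ has exactly two connected components.
\end{enumerate}
Moreover, after base change to the henselization of $S$ at $s$,
\begin{enumerate}
\setcounter{enumi}{1}
\item $(X,\Delta)$ has exactly two non-klt places, both have log discrepancy zero, and their centers dominate $\pi(X)$, and
\item $X$ is birational over $S$ to a fibration with generic fiber $\Pp^1$, on which the crepant transform of $\Delta$ is $\{0\}+\{\infty\}$.
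\end{enumerate}
\end{theorem}

Part (2) is the birational form of the plt property, and (3) is the birational form of a $\Pp^1$-link. The theorem applies, for instance, to schemes of any dimension over $\Zz$, over $\Zz_p[[T_1,\dots,T_n]]$, or over an imperfect field. It follows from Theorem \ref{thm:strong}, which also covers generalized pairs.

We sketch the proof. A cone reduces the problem to two non-klt places $v_0,v_1$ over a complete local ring. We join them by a geodesic of filtrations, as in \cite{XZ21,BLQ24}, and study the valuations on the Shilov boundaries of these filtrations. Their log discrepancy, defined by means of trace maps, is at most the interpolated one. This convexity is modelled on an argument of Xu and Zhuang \cite{XZ21}, and the use of traces on Canton's definition \cite{Can20} in characteristic $p$. Three more steps return us to divisors. Proposition \ref{prop:approx} approximates these valuations by divisorial ones without a resolution. Proposition \ref{prop:flux} shows that the Shilov boundaries connect $v_0$ to $v_1$. In the log canonical case approximation is not enough, and Proposition \ref{prop:lc} uses integrality to produce a segment of valuations whose rational points are lc places. The $\Pp^1$-link appears when this segment passes through the vertex valuation of the cone.

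In particular, we obtain the following form of the connectedness lemma.

\begin{corollary}\label{cor:conn}
Let $(X,\Delta)$ be a log pair and $\pi:X\to S$ a projective morphism with $-(K_X+\Delta)$ $\pi$-nef and $\pi^{-1}(s)$ connected. Then $\pi^{-1}(s)\cap\Nklt(X,\Delta)$ is connected or empty in each of the following cases: $-(K_X+\Delta)$ is $\pi$-big; $(X,\Delta)$ is not lc at some point of $\pi^{-1}(s)$; some non-klt center meets $\pi^{-1}(s)$ and does not dominate $\pi(X)$.
\end{corollary}

The proof also extends \cite[Corollary 1.5]{HH19} to excellent schemes, with no condition on the singularities.

\begin{corollary}\label{cor:centers}
Let $(X,\Delta)$ be a log pair and $\pi:X\to S$ a projective morphism with connected fibers and $-(K_X+\Delta)$ $\pi$-nef. If $C_0,C_1$ are non-klt centers, then every irreducible component of $\pi(C_0)\cap\pi(C_1)$ is the image of a non-klt center. In particular, for any log pair, an intersection of non-klt centers is a union of non-klt centers.
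\end{corollary}

\section{Preliminaries}

\subsection{Notations and conventions}
A sub-pair $(X,\Delta)$ is a normal integral scheme with an $\Rr$-divisor such that $K_X+\Delta$ is $\Rr$-Cartier. It is a log pair if $\Delta\ge0$. Valuations are real valued, and semivaluations may take the value $\infty$. Sets of these carry the topology of pointwise convergence.

For a rational $j$-canonical form $\eta$, a divisorial valuation $v=c\ord_E$, and a valuation $w$ with a center on $X$, put
\[
v(\eta)=c(\ord_E\eta+j),\qquad w_\Delta(\eta)=w(\dv_X\eta+j\Delta).
\]
Then $v(\eta)=v_\Delta(\eta)+jA(v)$, where $A$ is the log discrepancy of $(X,\Delta)$. A \emph{place} is a divisorial valuation over $X$, counted up to scaling. It is \emph{non-klt} if $A(v)\le0$ and \emph{negative} if $A(v)<0$. Centers are taken to be closed, and $\Nklt(X,\Delta)$ is the union of the non-klt centers. We do not need to know that this union is closed.

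Places lift under henselization and completion of a local base, with the same log discrepancy. Every place over the henselization arises in this way, and so does every place over the completion that is centered in the closed fiber. By Zariski's criterion, divisorial valuations stay divisorial under finite extension, and their restrictions to function subfields are divisorial or trivial.

A \emph{chain} is a finite sequence of closed sets in which consecutive ones meet. Two non-klt centers are \emph{linked} if they are joined by a chain of non-klt centers.

\begin{lemma}\label{lem:chain}
Let $\mathcal C$ be a connected set of valuations having centers on $X$. Any two of these centers are joined by a chain of centers of members of $\mathcal C$.
\end{lemma}
\begin{proof}
As $D$ runs over these centers, the open sets $\{w: w(\mathcal I_D)>0\}$ cover $\mathcal C$. If two of them meet, so do the corresponding centers.
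\end{proof}

We use the following two theorems.

\begin{theorem}[{\cite[Theorem 1.2]{Bha18}}]\label{thm:bhatt}
If $B$ is a regular Noetherian ring and $Z\to\Spec B$ is proper and surjective, then $B\to R\Gamma(Z,\Oo_Z)$ splits in $D(B)$.
\end{theorem}

By duality, the trace $H^0(Z,\omega_Z)\to\omega_B$ is then onto for every alteration $Z$. Our alterations are normal and projective.

\begin{theorem}[{\cite[Theorem A]{Mur25}}]\label{thm:van}
Let $g:Z\to W$ be a projective birational morphism of integral $\Qq$-schemes, with $Z$ regular. If $D\sim_\Qq0$ has simple normal crossing support, then $R^ig_*\omega_Z(-\lfloor D\rfloor)=0$ for $i>0$.
\end{theorem}

For the rest of this section, $(R,\mm)$ is a complete normal local domain of dimension $d=n+1\ge2$, with fraction field $K$. By the theorems of Cohen and Gabber \cite[Th\'eor\`eme 7.1]{GO08}, $R$ is finite and generically separable over $P=V[[T_1,\dots,T_n]]$, where $V$ is a complete discrete valuation ring. Let $\varpi$ be a uniformizer of $V$, let $F$ and $K_P$ be the fraction fields of $V$ and $P$, and put
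\[
K_0=F(T_1,\dots,T_n),\qquad \eta_0=dT_1\wedge\dots\wedge dT_n .
\]
For finitely generated extensions of $F$, models and valuations are taken over the base ring $V$. For finite extensions of $K_P$, they are taken over $P$. We write $\omega_L$ for the space of rational canonical forms of such a field $L$. Izumi's theorem \cite{Ree89} says that a divisorial valuation centered at $\mm$ is bounded on $R$ by a multiple of $\ord_\mm$.

Let $L/L'$ be finite and $w$ a valuation of $L'$. For $f\in L$, let $w(f)$ be the minimum of $u(f)$ over the extensions $u|w$. Thus $w(f)=\min w(c_i)/i$, where $z^m+c_1z^{m-1}+\dots+c_m$ is the minimal polynomial of $f$. Since the trace preserves regular forms, for $v$ divisorial and $\xi\in\omega_L$ we have
\begin{equation}\label{eq:trace}
v(\Tr\xi)\ge\min_{u|v}u(\xi).
\end{equation}
If $L/L'$ is separable, the logarithmic different is
\[
\delta(u/w)=\inf_{f\ne0}\bigl(w(\Tr_{L_u/L'_w}f)-u(f)\bigr)\in[0,\infty),
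\]
where $L_u,L'_w$ are the completions. It is additive in towers. For $v$ divisorial and $\eta\in\omega_{L'}$, the Hurwitz formula reads $u(\eta)=v(\eta)+\delta(u/v)$.

\subsection{Log discrepancies of arbitrary valuations}
Forms that are traces from all alterations are familiar from the theory of test modules; see \cite{BMP23,TY23}.

\begin{definition}
Let $L$ be a finite extension of $K_P$ in $\overline K$. A form $\xi\in\omega_L$ is \emph{stable} if it comes from $\varprojlim H^0(Z,\omega_Z)$, where $Z$ runs over the alterations of $\Spec P$ with function field in $\overline K$ and the maps are traces. For a valuation $w$ of $K$ centered at $\mm$ and $0\ne\eta\in\omega_K$, put
\[
w^+(\eta)=\sup\bigl\{w(f)+w\bigl(\eta/\Tr_{L/K}(f\xi)\bigr)\bigr\}.
\]
Here $L/K$ is finite, $f\in L$, $\xi\in\omega_L$ is stable, and $\Tr_{L/K}(f\xi)\neq0$.
\end{definition}

Finite modules over a complete local ring are linearly compact, so a filtered inverse system of nonempty cosets in them has a nonempty limit. Hence $\xi$ is stable as soon as it is a trace from $H^0(Z,\omega_Z)$ for every $Z$ whose function field contains $L$. By Theorem \ref{thm:bhatt}, nonzero stable forms exist. Stable forms lift to stable forms on finite extensions, and satisfy $u(\xi)>0$ for every divisorial $u$. So $v^+(\eta)\le v(\eta)$ for divisorial $v$, by \eqref{eq:trace}.

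Suppose that $w(\varpi)>0$. A \emph{vicinity} of $w$ is the set of valuations $v$ with $v(\varpi)=w(\varpi)$ that have the same center as $w$ on $\Spec B$. Here $B\subset\Oo_w$ is a given finitely generated algebra over the base ring. By putting elements $f^a/\varpi^b$ into $B$, we can force $v(f)$ to be close to $w(f)$ for finitely many $f$.

\begin{proposition}\label{prop:approx}
Let $w$ be a valuation of $K$ centered at $\mm$, with $w^+(\eta)<b$.
\begin{enumerate}
\item Every vicinity of $w$ contains a divisorial $v$ with $v(\eta)<b$.
\item If $w$ is discrete, then it is divisorial and $w^+(\eta)=w(\eta)$.
\end{enumerate}
\end{proposition}

The proof needs three lemmas.

\begin{lemma}\label{lem:up}
Let $L/L'$ be finite and separable, $U$ a vicinity of a valuation $w$ of $L$, and $\epsilon>0$. Then $w'=w|_{L'}$ has a vicinity in which every $v'$ has an extension $v\in U$ with $\delta(v/v')<\delta(w/w')+\epsilon$.
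\end{lemma}
\begin{proof}
By weak approximation, choose $h\in L$ with $w'(\Tr h)<w(h)+\delta(w/w')+\epsilon$ and $u(h)>w'(\Tr h)$ for all other $u|w'$. Extend $w$ to $\tilde w$ on a Galois closure, and let $\sigma$ run over the embeddings of $L$ in it. For $\tilde v$ in a suitable vicinity of $\tilde w$ we have
\begin{align*}
&\tilde v\sigma\in U\ \text{ and }\ \tilde v(\Tr h)<\tilde v(\sigma h)+\delta(w/w')+\epsilon &&\text{if }\tilde w\sigma=w,\\
&\tilde v(\sigma h)>\tilde v(\Tr h)&&\text{if }\tilde w\sigma\ne w.
\end{align*}
We may define this vicinity by the center of $\tilde w$ on a Galois equivariant normal projective model. Every $v'$ with the same center as $w'$ on the quotient, and the same value on $\varpi$, extends to such a $\tilde v$. As $\Tr$ is the sum of the local traces, some $v=\tilde v\sigma$ satisfies $v(h)+\delta(v/v')\le v'(\Tr h)$. Since $\delta\ge0$, this $\sigma$ is of the first kind, and $v$ is as required.
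\end{proof}

For a separating transcendence basis $x=(x_1,\dots,x_n)$ of $K_0/F$, put
\[
\lambda_x=\varpi^{-1}\dlog x_1\wedge\dots\wedge\dlog x_n,\qquad |x|_u=u(\varpi)+\sum|u(x_i)|.
\]
Call $\zeta\in\omega_{K_0}$ an \emph{$(x,\gamma)$-form} if $\Tr_{K_0/F(x)}\zeta=\lambda_x$ and $u(\zeta)>-\gamma|x|_u$ for all divisorial $u$. In the next lemma, the $x_i$ play the role of MacLane's key polynomials.

\begin{lemma}\label{lem:rational}
Let $U$ be a vicinity of a valuation $w$ of $K_0$, and $\epsilon>0$. There are $x$, $\gamma>0$ and a divisorial $v\in U$ such that $v(\eta_0)\le w(\eta_0/\zeta)+\epsilon$ for every $(x,\gamma)$-form $\zeta$.
\end{lemma}
\begin{proof}
Normalize $w(\varpi)=1$ and use induction on $n$. If $n=0$, take $v=w$. Otherwise write $K_0=K_1(T)$ and $\eta_0=\eta_1\wedge dT$, with $T=T_n$. Let $w_1=w|_{K_1}$, and let $k$ be the completion of $K_1$. Lift $w$ to a point of the Berkovich line over the completed algebraic closure of $k$.

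If this is the Gauss point of a closed disc of positive radius, let $D$ be that disc. If not, let $D$ be a closed disc of positive radius that contains the point and no zero or pole of the functions defining $U$. In both cases the Gauss point of $D$ gives a valuation $w_D\in U$, since a function without zeros and poles on $D$ has constant leading term there.

Let $m$ be the least degree over $k$ of an algebraic point of $D$. Perturbing its minimal polynomial, we find a monic separable $Q\in K_1[T]$ of degree $m$ with a root in $D$. It is irreducible over $k$. We have $w(Q)\ge w_D(Q)$, and $w=w_D$ on polynomials of degree less than $m$, as these have no zero in $D$. The image $Q(D)$ is a disc around $0$, and its preimage is the union of the conjugates of $D$. So $w'=w_D|_{K_1(Q)}$ is a Gauss valuation in $Q$, and $w_D$ is its only extension to $K_0$. Put $\delta_D=\delta(w_D/w')$.

By Lemma \ref{lem:up}, every $v'$ in some vicinity $U'$ of $w'$ extends to $v\in U$ with
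\[
\delta(v/v')+v(Q/Q')\le\delta_D+w_D(Q/Q')+\epsilon/2 .
\]
Every divisorial $v_1$ in a suitable vicinity $U_1$ of $w_1$ has a Gauss extension $v'\in U'$ with $v'(Q)$ rational. Indeed, if $w'(Q^e/a)=0$ for some $a\in K_1$ and $e>0$, take $e$ minimal and put $v'(Q^e/a)=0$. Otherwise take $v'(Q)$ close to $w'(Q)$. Then choose $U_1$ so that the finitely many polynomials in $Q$ that define $U'$ keep their dominant terms, and the ratios of these terms keep their signs of value and their residues.

Induction applied to $U_1$ and $\epsilon/2$ gives $x'$, $v_1$ and $\gamma\le1/m$. Let $v',v$ be as above and put $x=(x',Q)$. Since $v'(\eta_1\wedge\dlog Q)=v_1(\eta_1)$, we get
\begin{equation}\label{eq:upper}
v(\eta_0)\le v_1(\eta_1)+\delta_D+w_D(Q/Q')+\epsilon/2 .
\end{equation}

Let $\zeta$ be an $(x,\gamma)$-form. On $\Pp^1_{K_1}$ it has at most simple poles at $Q=0$ and $\infty$, and no others. So $\zeta=(H/Q)\eta_0$ with $H\in K_1[T]$ of degree less than $m$. Its trace to $K_1(Q)$ is $\zeta_1\wedge\dlog Q$, where $\zeta_1/\eta_1=\Tr(H/Q')\in K_1$ is the coefficient of $T^{m-1}$ in $H$. Applying \eqref{eq:trace} to Gauss extensions of weight zero shows that $\zeta_1$ is an $(x',\gamma)$-form. Also $w_1(\zeta_1/\eta_1)\ge w_D(H/Q')+\delta_D$. Hence
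\[
w(\eta_0/\zeta)\ge w_D(Q/H)\ge w_D(Q/Q')+\delta_D+w_1(\eta_1/\zeta_1).
\]
As $v_1(\eta_1)\le w_1(\eta_1/\zeta_1)+\epsilon/2$, the lemma follows from \eqref{eq:upper}.
\end{proof}

\begin{lemma}\label{lem:forms}
Given $x$, there is a nonzero $c\in V[T_1,\dots,T_n]$ with the following property. For every positive integer $N$ invertible in $F$, some $(x,(n+1)/N)$-form is, in $\omega_{K_P}$, a finite sum of forms $\Tr_{L/K_P}(c^{-1/N}\xi)$ with $\xi$ stable.
\end{lemma}
\begin{proof}
On $\Pp^n_V$ with affine coordinates $x$, let $D$ be the sum of the special fiber and the $n+1$ coordinate hyperplanes. Then $u(D)\le(n+1)|x|_u$. Let $P_0$ be the local ring of $V[T_1,\dots,T_n]$ with completion $P$. Choose $c$ with $u(c)\ge u(D)$ for all $u$ that are nonnegative on $P_0$.

Adjoining $N$-th roots of $\varpi$ and the $x_i$ gives a projective space $\Pp_N$ over $V[\varpi^{1/N}]$, on which $D$ pulls back to $ND_N$. The form $N^{-n-1}\lambda_x$ generates $\omega_{\Pp_N}(D_N)$ and has trace $\lambda_x$. For an alteration $Y\to\Pp_N$, apply Theorem \ref{thm:bhatt} to the map from the total space of $\Oo_Y(-1)$ to the affine cone over $\Pp_N$. In degree $n+1$, it shows that $H^0(Y,\omega_Y(D_N))\to H^0(\Pp_N,\omega_{\Pp_N}(D_N))$ is onto. By linear compactness, there is a trace compatible system $\xi_Y\in H^0(Y,\omega_Y(D_N))$ with trace $\lambda_x$.

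Fix a $Y$ whose function field contains $K_0$ and $c^{1/N}$, and which restricts to an alteration $Y_0$ of $\Spec P_0$. By \eqref{eq:trace}, the trace of $\xi_Y$ to $K_0$ is an $(x,(n+1)/N)$-form. The form $\xi=c^{1/N}\xi_Y$ is the trace of a regular form from every alteration of $Y_0$. It remains to prove that $\xi$ is stable on each component of $Y_0\otimes P$.

Let $Z\to Y_0\otimes P$ be an alteration of each component. By local duality, $\xi$ is a trace from $Z$ if it annihilates every $\alpha$ in the kernel of
\[
H^d_{(\varpi,T)}R\Gamma(Y_0,\Oo)\to H^d_{(\varpi,T)}R\Gamma(Z,\Oo).
\]
By Popescu's theorem \cite{Pop86}, $P$ is a filtered colimit of smooth $P_0$-algebras. So $\alpha$ dies on a projective surjective cover of $Y_0\otimes B$, for one such algebra $B$. Now $B$ has a section over a local \'etale extension of $P_0$. It therefore has one over the localization, at a maximal ideal, of the normalization $P_1$ of $P_0$ in a finite Galois extension. Pull the cover back along this section, extend it to a projective surjective cover of $Y_0\otimes P_1$, and take the fiber product of the Galois conjugates. This kills $\alpha$ at all maximal ideals of $P_1$. Taking a multisection, we see that $\alpha$ dies on an alteration of $Y_0$. Hence $\xi$ annihilates $\alpha$.
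\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
We may assume $\eta=\eta_0$. Suppose first that $K=K_P$. A vicinity of $w$ is defined by finitely many quotients of power series. Truncating these at a high order changes neither their values nor their residues, for $w$ or for valuations close to it. So the divisorial valuations in a small vicinity of $w|_{K_0}$ lift into the given vicinity. For $N\gg0$, Lemmas \ref{lem:rational} and \ref{lem:forms} give such a $v$ with $v(\eta_0)\le w^+(\eta_0)+w(c)/N+\epsilon$. This proves (1) for $K_P$.

In general, put $w'=w|_{K_P}$. By Lemma \ref{lem:up} and the Hurwitz formula, it suffices to show that $w^+(\eta_0)\ge w'^+(\eta_0)+\delta(w/w')$. Take $L,f,\xi$ as in the definition of $w'^+$. We may assume that $L$ contains the Galois closure $K'$ of $K/K_P$. Write $\Tr_{L/K'}(f\xi)=g\eta_0$. Some extension $u$ of $w'$ to $K'$ has $u(g)+\delta(u/w')\le w'(\Tr_{K'/K_P}g)$. After conjugating $L,f,\xi$, we may assume $u|w$. By weak approximation, there is $h\in K'$ with
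\[
w(\Tr_{K'/K}hg)<u(hg)+\delta(u/w)+\epsilon,\qquad w(hf)\ge u(h)+w'(f).
\]
Thus $w(hf)-w(\Tr_{K'/K}hg)>w'(f)-w'(\Tr_{K'/K_P}g)+\delta(w/w')-\epsilon$, as required.

For (2), let $O_0=P$, and let $O_{j+1}$ be the local ring at the center of $w'$ on the blow-up of the closed point of $O_j$. These rings are regular. Let $\theta_j$ generate $\omega_{O_j}$. If $\dim O_j\ge2$, then $w(\theta_j/\theta_{j+1})>0$. If this holds for all $j$, then $w(\eta_0/\theta_j)\to\infty$, since $w$ is discrete. But a divisorial $v$ dominating $O_j$ has $v(\eta_0)>v(\eta_0/\theta_j)$, which contradicts (1). So $w$ is divisorial. Then $\{w\}$ is a vicinity, and (1) gives $w(\eta)\le w^+(\eta)$.
\end{proof}

\subsection{Interpolating two valuations}\label{ss:interp}
Fix $v_i=\ord_{E_i}$ on $K$, for $i=0,1$, with centers $\pp_i\subset R$ such that
\begin{equation}\label{eq:primary}
\sqrt{\pp_0+\pp_1}=\mm .
\end{equation}
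Let $0<t<1$. Put $\ell_t(a,b)=(1-t)a+tb$, and $\ell_t(f)=\ell_t(v_0(f),v_1(f))$ for a function or form $f$. For a ring $R\subset B\subset\overline K$ and $f\in B$, put
\[
\chi_t(f)=\sup\Bigl\{\min_j\ell_t(f_j): f=\sum f_j,\ f_j\in B\Bigr\},\qquad
\hat\chi_t(f)=\lim_{N\to\infty}\frac{\chi_t(f^N)}N ,
\]
and $\Ff_i^a=\{f\in B:v_i(f)\ge a\}$.

\begin{lemma}\label{lem:criterion}
If $\chi_t(f)>\ell_t(a,b)$, then $f\in\Ff_0^a+\Ff_1^b$. Conversely, if $f\in\Ff_0^a+\Ff_1^b$ whenever $\ell_t(a,b)=\lambda$, then $\chi_t(f)\ge\lambda$. In computing $\chi_t(f)$, it suffices to use terms with $v_i(f_j)\ge v_i(f)$.
\end{lemma}
\begin{proof}
The first claim is clear. For the others we may assume $\ell_t(f)<\lambda$. Take a fine subdivision $(a_j,b_j)$ of the segment on $\ell_t=\lambda$ from $a_0=v_0(f)$ to $b_k=v_1(f)$. Choose $\alpha_j\in\Ff_0^{a_j}$ with $f-\alpha_j\in\Ff_1^{b_j}$, where $\alpha_0=f$ and $\alpha_k=0$. Then $f$ is the sum of the elements $\alpha_j-\alpha_{j+1}\in\Ff_0^{a_j}\cap\Ff_1^{b_{j+1}}$.
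\end{proof}

When $B\subset K$, put $\Supp f=\{(a,b)\in\Zz^2:f\notin\Ff_0^{a+1}+\Ff_1^{b+1}\}$. This is an upward closed subset of $(v_0(f),v_1(f))+\Nn^2$, so it has finitely many minimal elements. The lemma gives
\begin{equation}\label{eq:supp}
\chi_t(f)=\min_{\Supp f}\ell_t .
\end{equation}
For every $t$, the graded ring of $\chi_t$ is the bigraded ring
\[
G(B)=\bigoplus G_{ab},\qquad G_{ab}=\frac{\Ff_0^a\cap\Ff_1^b}{\Ff_0^{a+1}\cap\Ff_1^b+\Ff_0^a\cap\Ff_1^{b+1}},
\]
with $G_{ab}$ placed in degree $\ell_t(a,b)$.

Until the end of this subsection, assume $R\subset B\subset\Oo_{v_0}\cap\Oo_{v_1}$. The following points of the Shilov boundary of $\hat\chi_t$ will suffice for us.

\begin{definition}
A semivaluation $w\ge\hat\chi_t$ on $B$ is a \emph{peak} of $\chi_t$ if, for any finitely many $f_i\in B$ and $b_i<w(f_i)$, there is $g\in B$ with $w(g)<\infty$ and $\hat\chi_t(gf_i)>w(g)+b_i$ for all $i$.
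\end{definition}

A peak is positive on $\mm$ by \eqref{eq:primary}. By definition, it is minimal among the semivaluations that are $\ge\hat\chi_t$.

\begin{lemma}\label{lem:peak}
If $\hat\chi_t(f)<\infty$, there is a peak $w$ with $w(f)=\hat\chi_t(f)$.
\end{lemma}
\begin{proof}
Let $\nu$ be a power multiplicative seminorm, written additively, and suppose $\nu(h)<\infty$. Then $\nu_h(g)=\lim_N(\nu(gh^N)-N\nu(h))$ is again such a seminorm, and $\nu_h\ge\nu$. The element $h$, and all elements that were multiplicative for $\nu$, are multiplicative for $\nu_h$ and keep their values \cite[1.3.2]{BGR84}. Well-order $B$, starting with $f$. Beginning with $\hat\chi_t$, apply this operation to each element of finite value in turn, taking suprema at limit stages. The peak condition holds at every stage, with $g$ a product of elements already treated. The final seminorm is multiplicative.
\end{proof}

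\begin{lemma}\label{lem:izumi}
There is a nonzero $c\in R$ with the following property. If $w$ is a limit of peaks on $R$, for any values of $t$, and $w(c)<\infty$, then $w$ is a valuation.
\end{lemma}
\begin{proof}
For $0\ne c\in\varpi P$, the substitution $T_i\mapsto T_i+cz_i$ extends, by separability, to a homomorphism $\tau=\sum\tau_\alpha z^\alpha:K\to K[[z_1,\dots,z_n]]$. Suppose that $y\in K^\times$ is a simple root of a polynomial $q$ over $P$, and that $c\in yq'(y)^2P[y]$. Then Newton's method gives $\tau(y)\in yP[y][[z]]$. Choose $c$ so that this holds for generators of $R$, for uniformizers of the $v_i$, and for generators of $P$-algebras that localize to the $\Oo_{v_i}$. Then $\tau_\alpha R\subset R$ and $v_i(\tau_\alpha f)\ge v_i(f)$.

For a peak $w$, the semivaluation $f\mapsto\inf_\alpha w(\tau_\alpha f)$ lies between $\hat\chi_t$ and $w$, so it equals $w$. The inequalities $w(f)\le w(\tau_\alpha f)$ pass to limits. For $0\ne f\in P$, some $\tau_\alpha f$ is a unit times $\varpi^kc^{|\alpha|}$. So $w(c)<\infty$ implies that $w$ is finite on $P\setminus0$, and hence on $R\setminus0$.
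\end{proof}

Let $\omega(B)$ be the set of $\xi\in\omega_K$ with $u(\xi)>0$ for every divisorial $u$ that is nonnegative on $B$. The next lemma plays the role of Musta\c t\u a's summation formula \cite{Mus02}. It is the only place where we distinguish between characteristics.

\begin{lemma}\label{lem:sum}
Let $\xi\in\omega_L$ be stable, with $L/K$ finite. Let $f\in L$ be a root of $z^m+c_1z^{m-1}+\dots+c_m$, where $c_i\in B$ and $\hat\chi_t(c_i)>i\beta$. Then $\Tr_{L/K}(f\xi)$ is a sum of forms $\xi_j\in\omega(B)$ with $\ell_t(\xi_j)>\beta$.
\end{lemma}
\begin{proof}
\emph{Residue characteristic $p>0$.} Let $B^+$ be the integral closure of $B$ in $\overline K$, and write $\chi^+$ for $\chi_t$ on $B^+$. We claim that
\begin{equation}\label{eq:power}
\chi^+(g^p)=p\chi^+(g)\qquad(g\in B^+).
\end{equation}
Given this, $\chi^+$ is power multiplicative. So $\chi^+(c_i)>i\beta$, and hence $\chi^+(f)>\beta$. Write $f=\sum f_j$ in $B^+$ with $\ell_t(f_j)>\beta$, and lift $\xi$ to a stable form $\xi'$ on a field containing the $f_j$. By \eqref{eq:trace}, the forms $\xi_j=\Tr(f_j\xi')$ are as required.

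If $p=0$ in $R$, then \eqref{eq:power} follows by taking $p$-th roots. Otherwise let $q=p^{1/p}$. We first show that $\gamma:=\chi^+(q)>0$. The ideals $I_i=\{v_i>0\}$ of $B^+$ are radical, and $q^M\in I_0+I_1$ for some $M$, by \eqref{eq:primary}. So the image of $B^+$ in the reduced ring $B'=B^+/I_0\times B^+/I_1$ contains $q^MB'$. Put $e=(0,q)$. For $k\gg0$, all non-leading coefficients of $(z-e)^{p^k}$ lie in $q^MB'$. Lift this polynomial to a monic one over $B^+$. Any root of the lift maps to $e$. Hence $q\in I_0+I_1$, and $\gamma>0$.

Suppose that $\chi^+(g)=\lambda<\infty$ and $\chi^+(g^p)>p\lambda$. Take $\epsilon>0$ so small that $\chi^+(g^p)>p(\lambda+\epsilon)$ and $\epsilon':=2\epsilon/\min(t,1-t)<\gamma$. Let $\ell_t(a,b)=\lambda+\epsilon$, and put $\mathcal G=\Ff_0^{a-\epsilon'}\cap\Ff_1^{b-\epsilon'}$. Write $g$ as a sum of terms with $\ell_t>\lambda-\epsilon$. Each term lies in $\Ff_0^a$, in $\Ff_1^b$, or in $\mathcal G$. Group them accordingly as $g=g_0+g_1+h$. Then
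\[
\chi^+(g^p-g_0^p-g_1^p-h^p)\ge p\gamma+p(\lambda-\epsilon)>p(\lambda+\epsilon).
\]
By Lemma \ref{lem:criterion}, $h^p\in\Ff_0^{pa}+\Ff_1^{pb}$. So $h^p=h_0^p+h_1^p$ with $h_0\in\Ff_0^a$ and $h_1\in\Ff_1^b$, and this equation forces $h_0,h_1\in\mathcal G$. Now $(h-h_0-h_1)^p$ is $p$ times an integral form of degree $p$ in $h,h_0,h_1$. Hence $h-h_0-h_1\in q\mathcal G$, and $q\mathcal G\subset\Ff_0^a+\Ff_1^b$ because $\gamma>\epsilon'$. Thus $g\in\Ff_0^a+\Ff_1^b$. Lemma \ref{lem:criterion} gives $\chi^+(g)\ge\lambda+\epsilon$, a contradiction.

\emph{Residue characteristic zero.} We use the cellular resolution of Jow and Miller \cite{JM08}. Choose $N$ and nonzero $h_j\in B$ with $\ell_t(h_j)>N\beta$, such that each $c_i^{N/i}$ is a sum of some of the $h_j$. By Hironaka's theorem, there is a projective log resolution $Z$ of $\Spec R[h_j]$, of the divisors $D_j=\dv h_j$, and of the ideal $(h_j)=\Oo_Z(-D)$. By \eqref{eq:trace}, $\Tr(f\xi)$ is a section of $\omega_Z(-\lfloor D/N\rfloor)$.

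On the simplex $\{\mu_j\ge0,\ \sum\mu_j=1/N\}$, put $\mathcal L_\mu=\omega_Z(-\lfloor\sum\mu_jD_j\rfloor)$. Take a rational triangulation such that $\mathcal L_\mu$ is constant on the open cells. The interior cells give a cochain complex
\[
0\to\bigoplus_{\dim\sigma=0}\mathcal L_\sigma\to\dots\to\bigoplus_{\sigma\ \mathrm{maximal}}\mathcal L_\sigma\to\omega_Z(-\lfloor D/N\rfloor)\to0 .
\]
Locally its terms are sums of monomial ideals, so exactness can be checked one monomial at a time. The interior points $\mu$ for which a given monomial lies in $\mathcal L_\mu$ form an open convex set. This set is nonempty exactly when the monomial lies in the last term, since locally $D=D_j$ for some $j$. Its compactly supported cohomology is then one-dimensional and in top degree. So the complex is exact. By Theorem \ref{thm:van}, $\Tr(f\xi)$ is a sum of sections $\xi_\mu$ of the $\mathcal L_\mu$. These satisfy $u(\xi_\mu)>\sum\mu_ju(h_j)$ for every divisorial $u$ centered on $Z$, in particular for $v_0$ and $v_1$.
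\end{proof}

\begin{corollary}\label{cor:sum}
\begin{enumerate}
\item There are $0\ne c'\in R$ and $C$ such that $\chi_t(c'f)\ge\hat\chi_t(f)-C$ on $R$, for all $t$.
\item Let $w$ be a valuation which is a peak of $\chi_t$ on $B$. Let $b<w^+(\eta)$ and $h\in K^\times$. Then there is $g\in K^\times$ such that $g\eta$ is a sum of forms in $\omega(B)$ with $\ell_t>w(g)+b$, and $gh\eta$ is a sum of forms in $\omega(B)$ with $\ell_t>w(gh)+b$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), take a stable $0\ne\xi\in\omega_K$ and $0\ne\theta\in\operatorname{Hom}(\omega_R,R)$. Put $c'=\theta\xi$, and apply Lemma \ref{lem:sum} to $f\xi$.

For (2), write $\eta=\Tr(f\xi)$ with $\xi$ stable and $w(f)>b$. Multiplying $\eta$ and $f$ by an element of $R$, and shifting $b$, we may assume that the minimal polynomials of $f$ and $hf$ have coefficients $c_i$ and $h^ic_i$ in $R$. We have $w(c_i)>ib$. Apply the peak condition to $1$ and to these coefficients. It gives $g$ with $\hat\chi_t(g^ic_i)>i(w(g)+b)$ and $\hat\chi_t(g^ih^ic_i)>i(w(gh)+b)$. Now apply Lemma \ref{lem:sum} to $gf$ and $ghf$.
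\end{proof}

\subsection{The peaks connect the two valuations}
Here $B=R$, and $v_0,v_1$ are both centered at $\mm$. We allow $t=0,1$, where $\chi_t=v_t$ is its own unique peak. Let $\mathcal M$ be the compact space of semivaluations $w:R\to[0,\infty]$ with $w(\mm)\ge1/2$. Put
\[
\Sigma_t=\{\text{peaks of }\chi_t\}\cup\bigl\{\tfrac{2-t}2v_0,\ \tfrac{1+t}2v_1\bigr\},
\]
and let $\Kk$ be the closure of $\bigcup_t\Sigma_t$ in $\mathcal M$.

\begin{proposition}\label{prop:flux}
Let $0\ne c\in R$. For $H\gg0$, the valuations $v_0$ and $v_1$ lie in the same connected component of $\Kk_H=\{w\in\Kk:w(c)\le H\}$.
\end{proposition}
\begin{proof}
We put a measure $\mu_t$ on $\overline\Sigma_t$. We show that a definite amount of mass travels from $v_0$ to $v_1$, and that concavity prevents it from crossing a gap. Limits in the integer $M$ are taken along a fixed nonprincipal ultrafilter. The letter $C$ denotes constants depending only on $R,v_0,v_1,c$.

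\emph{Step 1: the measures.} A \emph{model function} on $\mathcal M$ is a function
\[
\psi(w)=\tfrac1q\min_{0\le i\le r}(w(f_i)+\rho_i),
\]
where $q\ge1$ and $\rho_i\ge0$ are integers, $f_i\in R\setminus0$, $\rho_0=0$ and $f_r=1$. Put
\[
e(\psi)=\tfrac1q\sup_M M^{1-d}\len R/(f_0,\mm^M).
\]
Model functions separate points, contain the constant $1=\min(w(\mm^2),1)$, and are closed under sums, minima and positive rational multiples. By the Stone--Weierstrass theorem, their differences are dense in $C(\mathcal M)$.

For a bounded function $u\le M$ on $\Sigma_t$, let $J(u)\subset R[\theta]$ be the ideal of polynomials $\sum g_j\theta^j$ with $w(g_j)+j\ge u(w)$ for all $w\in\Sigma_t$ and all $j$. Let $\Lambda(u)$ be its colength. Take $\psi$ with $q=1$, and consider $y=\sum f_i\theta^{\rho_i}z^i$ in the local ring $O$ of $R[\theta,z]$ at $(\mm,\theta)$. Gauss's lemma gives $J(u)O:y=J(u-\psi)O$. Therefore
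\[
D_\psi(u):=\Lambda(u)-\Lambda(u-\psi)=\len O/(J(u),y),
\]
which is increasing in $u$. Since $\theta J(u-1)\subset J(u)$ and $\mm^{2M}\subset J(u)$,
\begin{equation}\label{eq:lip}
D_\psi(u)-D_\psi(u-1)\le\len O/(\mm^{2M},y,\theta)\le e(\psi)(2M)^{d-1}.
\end{equation}
The last inequality is semicontinuity of length, under the specialization $z=0$.

Let $u_t$ equal $M$ on the peaks, and $\frac{2-t}2M$ and $\frac{1+t}2M$ on the other two points of $\Sigma_t$. If points coincide, take the larger value. Put $\mu_t(\psi)=\lim D_\psi(u_t)/M^d$. By \eqref{eq:lip}, this is at most $Ce(\psi)$ and is additive in $\psi$. It is also increasing in $\psi|_{\Sigma_t}$. So $\mu_t$ extends to a positive measure of mass at most $C$, supported on $\overline\Sigma_t$. Telescoping and \eqref{eq:lip} give, for every model function and every $\epsilon>0$,
\begin{equation}\label{eq:diff}
\Bigl|\mu_t(\psi)-\lim\frac{\Lambda(u_t)-\Lambda(u_t-\epsilon M\psi)}{\epsilon M^{d+1}}\Bigr|\le C\epsilon\, e(\psi)\sup\psi .
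\end{equation}
The same holds, with error $O(\epsilon)$, for nonnegative differences of model functions.

\emph{Step 2: concavity.} For $(a,b)\in\Nn^2$, put $a'=M-a$, $b'=M-b$ and
\begin{align*}
\beta_t(a,b)&=(1-t)\max(a',b'/2,0)+t\max(b',a'/2,0)\\
&=\max\bigl(\ell_t(a',b'),\ \tfrac{2-t}2a',\ \tfrac{1+t}2b',\ 0\bigr).
\end{align*}
Let $N_t(f)=\max_{\Supp f}\beta_t$. By \eqref{eq:supp} and Izumi's theorem, only pairs with $a,b\le CM$ matter, and
\[
N_t(f)=\max\bigl(M-\chi_t(f),\ \tfrac{2-t}2(M-v_0(f)),\ \tfrac{1+t}2(M-v_1(f)),\ 0\bigr).
\]
For a model function $\psi$ and $k=\lfloor\epsilon M/q\rfloor$, put
\[
N(f)=\max_i\bigl(N_t(ff_i^k)-k\rho_i\bigr),\qquad W_t(\psi)=\int_0^M\len R/\{N\le\lambda\}\,d\lambda .
\]
Let $\hat N$ be defined in the same way, with $\hat\chi_t$ in place of $\chi_t$. By Lemma \ref{lem:peak}, $\Lambda(u_t-kq\psi)=\sum_{j\ge0}\len R/\{\hat N\le j\}$. By Corollary \ref{cor:sum}(1), $\hat N\le N$ and $N(c'f)\le\hat N(f)+C$. As $\len R/(c',\mm^M)=O(M^{d-1})$, it follows that
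\[
W_t(\psi)=\Lambda(u_t-\epsilon M\psi)+O(M^d).
\]
So we may use $W_t(0)-W_t(\psi)$ as the numerator in \eqref{eq:diff}.

Let $g_{ab}=\len G_{ab}$. Two chains of ideals generate a distributive lattice, so $W_t(0)=\sum g_{ab}\beta_t(a,b)$. This is affine in $t$. Next, index the ideals $I_j=(\Ff_0^{a+1}+\Ff_1^{b+1}):f_i^k$ by $j=(a,b,i)$, and put $x_j=\max(\beta_t(a,b)-k\rho_i,0)$. Then $\{N\le\lambda\}=\bigcap_{x_j>\lambda}I_j$. The set function $J\mapsto\len R/\bigcap_{j\in J}I_j$ is increasing and submodular, and $W_t(\psi)$ is its Lov\'asz extension at $(x_j)$. Such an extension is increasing and convex \cite[Section 4]{Lov83}. Thus $W_t(\psi)$ is jointly convex in $t$ and the $\rho_i$. Letting $\epsilon\to0$ gives:
\begin{equation}\label{eq:concave}
\mu_t(\psi)\text{ is jointly concave in $t$ and the constants }\rho_i/q .
\end{equation}
Also $|W_t(\psi)-W_{t'}(\psi)|\le C|t-t'|M^{d+1}$. Optimizing $\epsilon$ in \eqref{eq:diff} gives
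\begin{equation}\label{eq:holder}
|\mu_t(\psi)-\mu_{t'}(\psi)|\le C\bigl(|t-t'|\,e(\psi)\sup\psi\bigr)^{1/2}.
\end{equation}
In particular, $\mu_t$ is weakly continuous on $[0,1]$.

\emph{Step 3: the endpoints.} We may assume $v_0\ne v_1$. We have $\Sigma_0=\{v_0,v_1/2\}$. For $\psi\ge0$, up to $O(M^d)$,
\[
\Lambda(u_0-\epsilon M\psi)=\sum g_{ab}\max\bigl(a'-\epsilon M\psi(v_0),\ b'/2-\epsilon M\psi(v_1/2),\ 0\bigr).
\]
Write $g\{\cdots\}$ for $\lim M^{-d}\sum g_{ab}$, summed over the indicated set. Then $\mu_0(1)=g\{\max(a',b')>0\}$. Formula \eqref{eq:diff} for differences gives $\mu_0(\{v_1/2\})\le g\{b'>\max(2a',0)\}$. Symmetrically, $\mu_1(\{v_0/2\})\le g\{a'>\max(2b',0)\}$. Therefore
\begin{equation}\label{eq:mass}
\mu_0(\{v_0\})-\mu_1(\{v_0/2\})\ge g\{a,b<M/2\}=\lim\frac{\len R/(\Ff_0^{M/2}+\Ff_1^{M/2})}{M^d}>0,
\end{equation}
by Izumi's theorem.

\emph{Step 4: no mass crosses a gap.} Let $H$ be large, and suppose that $v_0$ and $v_1$ lie in different components of the compact set $\Kk_{2H}$. Then $\Kk_{2H}=U_0\sqcup U_1$, where $U_i$ is compact and contains the segment from $v_i/2$ to $v_i$. Choose model functions $\psi_0,\psi_1$ and $\kappa>0$ with $\psi_0>\psi_1+2\kappa$ on $U_0$ and $\psi_0<\psi_1$ on $U_1$. After scaling, $\sup\psi_i\le1$ and $e(\psi_i)\le1$. Put
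\[
h(x)=\frac1H\int_H^{2H}\min(x,y)\,dy,\qquad
\Phi(t,\rho)=\int h\bigl(w(c)+\min(\psi_0,\psi_1+\rho)\bigr)\,d\mu_t(w).
\]
For rational $\rho\ge0$ and $y$, the function $\min(w(c)+\psi_0,w(c)+\psi_1+\rho,y)$ is a model function with $e\le C$. So $\Phi$ is concave by \eqref{eq:concave}. By \eqref{eq:holder}, $\phi(t)=\Phi(t,0)$ satisfies $|\phi(t)-\phi(t')|\le C(H|t-t'|)^{1/2}$. Being concave, $\phi$ has Lipschitz constant at most $C(H/\delta)^{1/2}$ on $[\delta/2,1-\delta/2]$.

We have $|h''|\le1/H$, and $h$ is constant on $[2H,\infty)$. So for $0\le\rho\le2\kappa$,
\[
|\Phi(t,\rho)-\phi(t)-\rho m(t)|\le C\rho^2/H,\qquad m(t):=\int_{U_0}h'(w(c)+\psi_1)\,d\mu_t .
\]
The last integrand, extended by zero, is continuous on $\Kk$. So $m$ is continuous, and $m(0)-m(1)$ is the left side of \eqref{eq:mass}. Concavity gives $\Phi(t+\tau,0)+\Phi(t-\tau,2\rho)\le2\Phi(t,\rho)$. Hence, for $0<\rho\le\kappa$,
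\[
m(t-\tau)-m(t)\le\frac{2\phi(t)-\phi(t-\tau)-\phi(t+\tau)}{2\rho}+\frac{C\rho}H .
\]
Subdivide $[\delta,2\delta]$ into very small equal steps $\tau$, take $\rho=(H/\delta)^{3/4}\tau$, and add these inequalities. The second differences telescope, and we get $m(\delta)-m(2\delta)\le C(\delta/H)^{1/4}$. The same bound holds on $[1-2\delta,1-\delta]$. Summing over $\delta=2^{-j}$, $j\ge2$, gives $m(0)-m(1)\le CH^{-1/4}$. For large $H$, this contradicts \eqref{eq:mass}.
\end{proof}

\section{A strong connectedness theorem}

The following statement contains Theorem \ref{thm:main}. It applies to a generalized pair by taking for $X'$ a model on which the nef part descends.

\begin{theorem}\label{thm:strong}
Let $O$ be a local ring and $\pi:X\to\Spec O$ a projective morphism, with $X$ normal and integral and $H^0(X,\Oo_X)=O$. Let $f:X'\to X$ be projective and birational. Let $(X',\Delta')$ be a sub-pair such that $f_*\Delta'\ge0$ and $-(K_{X'}+\Delta')$ is nef over $O$. Take the centers of its non-klt places on $X$, and suppose that two of these centers are not linked. Then
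\begin{enumerate}
\item there are exactly two non-klt places, both have log discrepancy zero, and their centers dominate $\Spec O$, and
\item the function field of $X$ is that of $\Pp^1_\kappa$, for a field $\kappa\supset O$. The two non-klt places are $0$ and $\infty$, and every other closed point of $\Pp^1_\kappa$ has log discrepancy one.
\end{enumerate}
\end{theorem}

We begin with the local situation. Let $R,v_0,v_1$ be as in \S\ref{ss:interp}, and let $g:Y\to\Spec R$ be projective and birational. Let $(Y,\Delta)$ be a sub-pair such that $g_*\Delta\ge0$ and $-(K_Y+\Delta)$ is $g$-nef. Assume that $v_0,v_1$ are non-klt places, with centers $C_0,C_1$ on $Y$. For $w$ centered at $\mm$, put
\[
A^+(w)=w^+(\eta)-w_\Delta(\eta),\qquad A_t=(1-t)A(v_0)+tA(v_1).
\]
The function $A^+$ does not depend on $\eta$, and it is lower semicontinuous as a supremum of continuous functions. By Proposition \ref{prop:approx}, it equals $A$ on divisorial valuations. Moreover, if $A^+(w)<0$, then the center of $w$ on $Y$ is the center of a negative place. We write $\omega_R^{[j]}$ for the reflexive powers of $\omega_R$.

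\begin{lemma}\label{lem:convex}
Let $w$ be a valuation with $w\ge\ell_t$ on $R$. Then $w_\Delta(\xi)\ge\ell_t(\xi)-jA_t$ for $\xi\in\omega_R^{[j]}$, $j\ge0$. If $w$ is a peak of $\chi_t$ on $R$, then $A^+(w)\le A_t$.
\end{lemma}
\begin{proof}
The divisor $D=\dv_Y\xi+j\Delta$ is anti-nef, and $g_*D\ge0$. Choose an anti-ample Cartier divisor $E$ such that $g_*E$ is effective with sufficiently large support. Perturbing $D+\epsilon E$, we see that $D$ is a limit of anti-ample $\Qq$-Cartier divisors $D'$ with $g_*D'\ge0$. For $N$ divisible enough, $\Oo_Y(-ND')$ is generated by an ideal of $R$. Hence $w(D)\ge(1-t)v_0(D)+tv_1(D)$, which is the first claim.

Let $w$ be a peak and $b<w^+(\eta)$. Corollary \ref{cor:sum}(2) gives $h\eta=\sum\xi_j$ with $\xi_j\in\omega_R$ and $\ell_t(\xi_j)>w(h)+b$. By the first claim, $w_\Delta(\eta)>b-A_t$.
\end{proof}

\begin{proposition}\label{prop:neg}
Suppose that $v_0$ or $v_1$ is negative. Then there is a chain $D_1,\dots,D_k$ of centers of negative places, all in $g^{-1}(\mm)$, with $D_1\subset C_0$ and $D_k\subset C_1$.
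\end{proposition}
\begin{proof}
Every divisorial $v$ over $R$ is a limit, as $\epsilon\to0$, of valuations $v^\epsilon\ge v+\epsilon\ord_\mm$ that are divisorial for rational $\epsilon$. If $v=\ord_E$ is centered at $\mm$, take $(1+\epsilon)v$. Otherwise, pass to a proper model on which $E$ appears and $\mm$ becomes invertible. Localize at a generic point of the closed fiber of $E$, and resolve this surface \cite{Lip78}. Then take the monomial valuation of weights $(1,\epsilon)$ at a normal crossing of $E$ with the closed fiber.

In particular, $v_0\le C\ord_\mm$ by Izumi's theorem. So $tv_1\le\hat\chi_t\le v_1^{C(1-t)}$ on $R$, and $\hat\chi_t\to v_1$ as $t\to1$.

There are nonzero ideals $\mathfrak a,\mathfrak b\subset R$ with $w(\mathcal I_{C_1})=w(\mathfrak a)-w(\mathfrak b)$ for all $w$. Take $h\in\mathfrak b$ with $v_1(h)=v_1(\mathfrak b)$, and $c$ as in Lemma \ref{lem:izumi}. Let $w$ be a peak of $\chi_t$ with $w(ch)=\hat\chi_t(ch)$. It is a valuation centered at $\mm$, and $A^+(w)\le A_t<0$. For $t$ close to $1$,
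\[
w(\mathcal I_{C_1})\ge tv_1(\mathfrak a)+tv_1(c)-\hat\chi_t(ch)>0,
\]
since the middle term tends to $v_1(\mathcal I_{C_1})$. So $C_1\cap g^{-1}(\mm)$ contains the center of a negative place. The same holds for $C_0$.

We may therefore assume that $v_0$ and $v_1$ are both negative and centered at $\mm$. Choose $c$ for this new pair, and apply Proposition \ref{prop:flux}. By Lemma \ref{lem:izumi}, the set $\Kk_H$ consists of valuations. By Lemma \ref{lem:convex} and semicontinuity, $A^+\le\frac12\max_iA(v_i)<0$ on it. Now apply Lemma \ref{lem:chain} to the component containing $v_0$ and $v_1$.
\end{proof}

\begin{proposition}\label{prop:lc}
Suppose that no negative place is centered at $\mm$. Then there is a multiplicative set $\mathcal T\subset\bigcup_{j\ge0}(\omega_R^{[j]}\setminus0)$ such that the ring
\[
R'=\{\xi/\zeta:\ \xi\in\omega_R^{[j]},\ \zeta\in\mathcal T\cap\omega_R^{[j]},\ j\ge0\}
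\]
has the following properties.
\begin{enumerate}
\item $G=G(R')$ is a domain whose nonzero bihomogeneous elements are units.
\item For $0<t<1$, the function $\chi_t$ on $R'$ is a valuation $w_t$ centered at $\mm$. Together with $w_0=v_0$ and $w_1=v_1$, these form a continuous path.
\item For rational $t$, $w_t$ is a non-klt place. For every $t$, the center of $w_t$ on $Y$ is that of $w_{t'}$ for some nearby rational $t'$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Proposition \ref{prop:neg}, $A(v_0)=A(v_1)=0$. Put $\ell=\ell_{1/2}$. As seen in that proof, $\hat\chi_{1/2}$ is finite on $R\setminus0$. So Lemmas \ref{lem:peak} and \ref{lem:izumi} give a valuation $w$ which is a peak of $\chi_{1/2}$ on $R$. By hypothesis, $A^+(w)\ge0$. By Lemma \ref{lem:convex}, $w_\Delta\ge\ell$ on each $\omega_R^{[j]}$. Let $\mathcal T$ be the set of nonzero forms for which equality holds. Then $w\ge\ell$ on $R'$, and a nonzero $h\in R'$ with $w(h)=\ell(h)$ is a unit.

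Let $h\in K^\times$ and $\epsilon>0$. Since $A^+(w)\ge0$, Corollary \ref{cor:sum}(2) gives a nonzero form $\zeta$ with decompositions $\zeta=\sum\zeta_i$ and $h\zeta=\sum\xi_j$ in $\omega_R$, such that
\[
\ell(\zeta_i)>w_\Delta(\zeta)-\epsilon,\qquad \ell(\xi_j)>w_\Delta(h\zeta)-\epsilon .
\]
On the other hand, $w_\Delta(\zeta)\ge\min\ell(\zeta_i)$ and $w_\Delta(h\zeta)\ge\min\ell(\xi_j)$. So both $w_\Delta(\zeta)$ and $w_\Delta(h\zeta)$ are within $\epsilon$ of $\frac12\Zz$. As $\epsilon$ is arbitrary, $w(K^\times)\subset\frac12\Zz$, and then also $w_\Delta(\omega_K\setminus0)\subset\frac12\Zz$. Now take $\epsilon=1/2$. We get $\ell(\zeta_i)\ge w_\Delta(\zeta)$ and $\ell(\xi_j)\ge w_\Delta(h\zeta)$. In particular some $\zeta_i$, say $\zeta_1$, lies in $\mathcal T$. With $y=\zeta/\zeta_1$, we have $y,hy\in R'$ and, on $R'$,
\begin{equation}\label{eq:tight}
\chi_{1/2}(y)=w(y),\qquad \chi_{1/2}(hy)=w(hy).
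\end{equation}

Let $\mathfrak q$ be the kernel of $G\to\gr_wK$. If the initial form of $h\in R'$ lies in $\mathfrak q$, then by \eqref{eq:tight} it is killed by the initial form of $y$, which is not in $\mathfrak q$. So $\mathfrak qG_{\mathfrak q}=0$. Hence $\mathfrak q$ is a minimal prime, and is therefore bihomogeneous. A bihomogeneous element of $\mathfrak q$ is then killed by a bihomogeneous element outside $\mathfrak q$. The latter is the class of some $h$ with $w(h)=\ell(h)$, so it is a unit. Thus $\mathfrak q=0$, and (1) follows.

For $0\ne h\in R'$, the set $\Supp h$ is nonempty, since $\chi_{1/2}\le w$. So each $w_t=\chi_t$ is finite on $R'\setminus0$. It is a valuation because its graded ring $G$ is a domain. By \eqref{eq:supp}, it is piecewise linear in $t$ on each element.

By Lemma \ref{lem:criterion}, $w_t$ is also the function $\chi_t$ of the ring $B=R'\cap\Oo_{v_0}\cap\Oo_{v_1}$, so it is a peak on $B$. A form $\xi\in\omega(B)$ is regular along every divisor of $\Spec R$ on which no member of $\mathcal T$ vanishes. So $\xi/\zeta_1\in R'$, and
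\[
(w_t)_\Delta(\xi)=w_t(\xi/\zeta_1)+(w_t)_\Delta(\zeta_1)\ge\ell_t(\xi).
\]
As in Lemma \ref{lem:convex}, this gives $A^+(w_t)\le0$. For rational $t$, $w_t$ is discrete, so it is a non-klt place by Proposition \ref{prop:approx}(2). For irrational $t$, the minimum in \eqref{eq:supp} is attained at a single point. So finitely many given elements keep their initial forms when $t$ varies slightly, and the center on $Y$ does not change. This proves (3).

It remains to show that $w_t\to v_0$ as $t\to0$; the other end is symmetric. On $\gr_{v_0}R'$, the valuation $v_1$ induces a filtration $\bar v_1$ with graded ring $G$. So $\bar v_1$ is a semivaluation. By \eqref{eq:supp}, it suffices to show that its kernel $\mathfrak n$ is zero. For a domain $D$ over $R$, with $\bar R$ the image of $R$, put $\dim^*D=\dim\bar R+\operatorname{trdeg}_{\bar R}D$. Then $\dim^*\gr_{v_0}R'=d$. If $\mathfrak n\ne0$, the dimension inequality gives $\dim^*(\gr_{v_0}R'/\mathfrak n)<d$. Abhyankar's inequality then gives $\operatorname{trdeg}_{R/\mm}G<d$. But $G$ is the graded ring of the divisorial valuation $w_{1/2}$, so this transcendence degree is $d$.
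\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
\emph{Step 1: the cone.} Let $Z_0,Z_1\subset X$ be disjoint non-klt centers. Localize $O$ at a generic point $s$ of $\pi(Z_0)\cap\pi(Z_1)$. Let $\mathcal L$ be very ample on $X$, and $\tilde R=\bigoplus_{j\ge0}H^0(X,\mathcal L^j)$. Let $q:\tilde Y\to X'$ be the total space of $f^*\mathcal L^{-1}$, with zero section $X_0$, and put $\tilde\Delta=q^*\Delta'+X_0$. Then $\tilde Y\to\Spec\tilde R$ is projective and birational, the pushforward of $\tilde\Delta$ is effective, and $K_{\tilde Y}+\tilde\Delta\sim q^*(K_{X'}+\Delta')$.

Let $R$ be the completion of $\tilde R$ at the vertex over $s$, and $(Y,\Delta)$ the base change of $(\tilde Y,\tilde\Delta)$. The closed fiber of $Y$ is $X'_s$. The places defining $Z_0,Z_1$ pull back by $q$, and lift to non-klt places $v_0,v_1$ of $(Y,\Delta)$. By the choice of $s$, the cones over $Z_0$ and $Z_1$ meet only at the vertex over $s$. So \eqref{eq:primary} holds.

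Let $v$ be a non-klt place of $(Y,\Delta)$ centered at $\mm$. If $v$ is trivial on the function field $K(X)$, then $O$ is a field and $v$ is a multiple of $\ord_{X_0}$, which has log discrepancy zero. Otherwise $v|_{K(X)}=c\ord_E$ for a divisor $E$ on some model. Over the generic point of $E$, the pair $(\tilde Y,\tilde\Delta)$ is crepant to a normal crossing pair with boundary $(1-A(E))q^*E+X_0$. So $cA(E)\le A(v)\le0$, and $v$ restricts to a non-klt place of $(X',\Delta')$.

Now suppose that $Z_0$ and $Z_1$ are not linked. If a negative place $v$ were centered at $\mm$, then Proposition \ref{prop:neg}, applied to $(v,v_0)$ and $(v,v_1)$, would link them. So Proposition \ref{prop:lc} applies. By Lemma \ref{lem:chain}, the path $w_t$ links $Z_0$ and $Z_1$ unless $O$ is a field and some $w_{t_0}$ is a multiple of $\ord_{X_0}$. Thus $s$ was the generic point. Every non-klt center fails to be linked to $Z_0$ or to $Z_1$, so all non-klt centers dominate the original base. We may therefore continue with $O$ a field.

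\emph{Step 2: the fibration.} Neither $\pp_i$ equals $\mm$, so by \eqref{eq:primary} neither contains the other. The initial form of an element of $\pp_0\setminus\pp_1$, for $t$ close to $1$, lies in some $G_{a0}$ with $a>0$. Likewise $G_{0b}\ne0$ for some $b>0$. So $G$ is a Laurent polynomial ring in two variables over the field $\kappa=G_{00}\supset O$. Also, no two $w_t$ are proportional, so $t_0$ is unique. It is rational because $w_{t_0}$ is discrete. The residue field of $w_{t_0}$ is $K(X)$. Hence $K(X)=\kappa(z)$, where $z$ is a monomial of $w_{t_0}$-degree zero.

For $t$ close to $t_0$, the $w_t$-initial form of an element is an extreme term of its $w_{t_0}$-initial form. Apply this to generators of affine charts on which $z=0$ and $z=\infty$ are divisors. After inverting $z$ if necessary, $w_t|_{K(X)}$ is a positive multiple of $\ord_{z=0}$ for $t$ slightly below $t_0$, and of $\ord_{z=\infty}$ for $t$ slightly above. So $0$ and $\infty$ are non-klt places. By Lemma \ref{lem:chain}, their centers are linked to $Z_0$ and $Z_1$ respectively, and hence not to each other.

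View $G=\gr_{w_{t_0}}R'$ inside the fraction field of $\tilde R$. Let $\zeta^{\rm in}$ denote the lowest degree term of $\zeta\in\mathcal T$. Then $G$ consists of the quotients $\xi/\zeta^{\rm in}$, with $\xi\in\omega_{\tilde R}^{[j]}$ and $\zeta\in\mathcal T\cap\omega_R^{[j]}$. So $G$ is the intersection of the local rings of those divisors of $\Spec\tilde R$ on which no $\zeta^{\rm in}$ vanishes. A defining family of a Krull domain contains all its essential valuations. Hence every closed point of $\Pp^1_\kappa\setminus\{0,\infty\}$ is a divisor on $X$, and has log discrepancy at most one. The pullback of $-(K_{X'}+\Delta')$ to $\Pp^1_\kappa$ has degree
\[
2-\sum_x(1-A(x))\deg x\ge0 .
\]
Therefore $A(0)=A(\infty)=0$, all other points have $A(x)=1$, and this degree is zero.

\emph{Step 3: there is no other place.} A third non-klt place $v$ would be nontrivial on $\kappa$. Let $O'\subset\kappa$ be the divisorial valuation ring it defines. Resolve the map $\Pp^1_{O'}\dashrightarrow X'$ by blowing up points, to get a regular surface $W$. The pullback of $-(K_{X'}+\Delta')$ to $W$ is nef over $O'$ and has degree zero on the generic fiber. So it is numerically trivial over $O'$. By the negativity lemma, the crepant sub-pair on $W$ is pulled back from $(\Pp^1_{O'},\{0\}+\{\infty\}+bE)$, where $E$ is the special fiber.

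Since $v$ is non-klt and centered in $E$, we have $b\ge1$. The curves on $W$ in the chain joining $\{0\}$ to $\{\infty\}$ are lc places of $(\Pp^1_{O'},\{0\}+\{\infty\}+E)$. So they are non-klt places of $(X',\Delta')$. This links the centers of $0$ and $\infty$, a contradiction.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replace $S$ by its henselization at $s$. This changes neither the fiber nor its intersection with the non-klt locus. Now $X$ is normal and connected, hence integral, and $O=H^0(X,\Oo_X)$ is a henselian local domain. By properness, every non-klt center has a nonempty connected closed fiber, and two centers that meet also meet in the closed fiber. So linked centers meet the same connected component of $\pi^{-1}(s)\cap\Nklt(X,\Delta)$. Hence two centers are not linked, and Theorem \ref{thm:strong} with $X'=X$ gives (2) and (3). There are then only two centers, and (1) follows.
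\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conn}]
Suppose that the intersection is disconnected. Theorem \ref{thm:main}(2) excludes the last two cases. By Theorem \ref{thm:main}(3), $K_X+\Delta$ has degree zero on a family of curves covering the generic fiber of $\pi$. So $-(K_X+\Delta)$ is not $\pi$-big.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:centers}]
Localize $S$ at the generic point $s$ of a component of $\pi(C_0)\cap\pi(C_1)$, and pass to the Stein factorization. We need a non-klt center lying over $s$, so we may assume that neither $C_i$ lies over $s$. If $C_0\cap C_1=\emptyset$, take the cone of Step 1 in the proof of Theorem \ref{thm:strong}. Otherwise take $Y=\Spec R$, where $R$ is the completed local ring of $X$ at a generic point of $C_0\cap C_1$. In both cases \eqref{eq:primary} holds. Either a negative place is centered at $\mm$, or Proposition \ref{prop:lc} gives a non-klt place centered there. Its restriction to $K(X)$ is a non-klt place whose center lies over $s$. For the last assertion, take $\pi$ to be the identity.
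\end{proof}

The cone construction uses projectivity, and we do not treat proper morphisms that are not projective.

\end{document}
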